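\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\LL}{\mathcal{L}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hhh}{\mathtt{h}}
\newcommand{\iii}{\mathtt{i}}
\newcommand{\jjj}{\mathtt{j}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fii}{\varphi}
\newcommand{\ualpha}{\overline{\alpha}}
\newcommand{\lalpha}{\underline{\alpha}}
\DeclareMathOperator{\dimm}{dim_M}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\diml}{dim_L}
\DeclareMathOperator{\diam}{diam}
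\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{Dimension of typical sub-self-affine sets and their nonlinear counterparts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
K\"aenm\"aki and Vilppolainen determined the dimension of a sub-self-affine set for almost all translations when the linear parts have norm less than $\frac12$. We extend their theorem to nonlinear and nonconformal contractions of $\R^d$ with arbitrary Lipschitz constants below one. Maps which satisfy their hypotheses need only be translated, and the others are perturbed by a random smooth vector field. Almost surely, every sub-attractor has Hausdorff and Minkowski dimension given by the zero of the pressure, and every ergodic measure has its Lyapunov dimension. No separation or domination is assumed. We also show that translations alone do not suffice for nonlinear maps.
\end{abstract}

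\maketitle

\section{Introduction}

Let $f_1,\ldots,f_\kappa$ be contractions of a compact subset of $\R^d$. Such a family is an \emph{iterated function system (IFS)}, and by Hutchinson \cite{Hut} exactly one nonempty compact set, the \emph{attractor}, is the union of its own images. We call a nonempty compact set $E$ a \emph{sub-attractor} if
\begin{equation*}
  E \subset \bigcup_{i=1}^\kappa f_i(E).
\end{equation*}
For similitudes these are the sub-self-similar sets of Falconer \cite{Fal95}, who asked whether their Hausdorff and Minkowski dimensions always agree. For affine maps they are the sub-self-affine sets of K\"aenm\"aki and Vilppolainen \cite{KV}. Building on Falconer \cite{Fal88}, Solomyak \cite{Sol}, and Jordan, Pollicott, and Simon \cite{JPS}, they proved the following in \cite[Theorem 5.2]{KV}. Fix a subshift and invertible linear parts of norm less than $\frac12$. Then, for almost all translations, both dimensions of the corresponding set equal $\min\{s,d\}$, where $s$ is the zero of the pressure, and an ergodic measure attains this value.

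Some form of typicality is needed. Jurga \cite{Jur} found a sub-self-affine set whose Minkowski dimension does not exist, and Zhang \cite{Zha} answered Falconer's question in the negative. For affine maps the theory has advanced considerably. Feng, Lo, and Ma \cite{FLM} studied typical images of arbitrary analytic sets of codings, and the dimension of the attractor is known under separation and irreducibility assumptions by B\'ar\'any, Hochman, and Rapaport \cite{BHR} and Li, Pan, and Zhang \cite{LPZ}. Less is known for maps which are neither affine nor conformal. Feng and Simon \cite{FS1} showed that the zero of the pressure remains an upper bound. In \cite{FS2} they proved that it is typically attained under a generalized transversality condition, which they verified for translations of some special systems, such as dominated triangular ones. Work of Li, Pan, Tong, and Xu on nonlinear planar systems is discussed in the introduction of \cite{LPZ}.

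In Theorem \ref{thm:main} we remove both affinity and the bound $\frac12$ from the theorem of \cite{KV}. We allow any number of the maps to be arbitrary $C^2$ contracting embeddings, and for those maps we replace the random translation vector by a random $C^\infty$ vector field. Almost surely, the conclusion of \cite{KV} then holds for all sub-attractors at once, and every ergodic measure has its Lyapunov dimension. If no map is of the new kind, this is the theorem of \cite{KV} with an exceptional set independent of the subshift. Uniformity of this sort was obtained in related settings by Jordan and Rapaport \cite{JR}, B\'ar\'any, Simon, and \'Spiewak \cite{BSS}, and B\'ar\'any and Mohammadpour \cite[\S 7]{BM}, and our contribution lies in the other cases. In particular, perturbing all the maps shows that the dimension formula holds for a prevalent, and hence dense, set of $C^k$ systems, for every $2\le k\le\infty$ and in every dimension. To our knowledge, this is new for $d\ge3$ even for the attractor itself.

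The price is that the perturbations form an infinite-dimensional family. Translations are certainly not enough. In Example \ref{ex:nonlinear} we construct a planar $C^\infty$ system with Lipschitz constants less than $\frac12$ and a subshift for which the Hausdorff and Minkowski dimensions differ for almost all small translations. Example \ref{ex:norm} shows the same for similitudes with ratio slightly above $\frac12$.

The difficulty with nonlinear maps is that a perturbation moves the strongly contracted directions as well as the points. We avoid this by varying the maps near a point which an orbit visits only once, a device in the spirit of Kaloshin and Hunt \cite{KH}. Such points exist if the projected measure has positive dimension. The proof therefore runs twice: a crude transversality estimate gives positive dimension, and this makes the sharp estimate available. To handle all ergodic measures together we compare them with one reference measure, following the idea of \cite{JR,BSS}.

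\section{Setting and preliminaries}\label{sec:setting}

Our symbolic notation is that of \cite{KV}. The alphabet $I$ has $\kappa\ge2$ letters, $I^\infty=I^\N$, and $\sigma$ is the left shift. For a finite or infinite word $\iii=(i_1,i_2,\ldots)$, its prefix of length $n$ is $\iii|_n$. A finite word $\iii$ has length $|\iii|$ and determines the cylinder $[\iii]$. The longest common prefix of $\iii$ and $\jjj$ is $\iii\wedge\jjj$. A \emph{subshift} is a nonempty compact set $K\subset I^\infty$ with $\sigma(K)\subset K$, and $K_n=\{\iii|_n:\iii\in K\}$. By an ergodic measure we mean an ergodic $\sigma$-invariant probability measure $\mu$ on $I^\infty$, and $h(\mu)$ is its entropy. We write $\dimm$ for the upper Minkowski dimension. The Hausdorff dimension of a measure is the infimum of the dimensions of Borel sets of positive measure. It equals the essential infimum of the lower local dimension.

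Fix a compact convex set $Z\subset\R^d$ with nonempty interior, a point $o\in Z$, and $0<\theta\le1$. A \emph{smooth IFS} is a tuple $g=(g_i)_{i\in I}$ of injective maps from $Z$ into its interior whose derivatives are $\theta$-H\"older, invertible, and of norm less than one. By compactness there are $0<\lalpha\le\ualpha<1$ with
\begin{equation}\label{eq:bilip}
  \lalpha|x-y|\le|g_i(x)-g_i(y)|\le\ualpha|x-y|
\end{equation}
for all $x,y\in Z$ and $i\in I$. For $\iii\in I^n$ put $g_\iii=g_{i_1}\circ\cdots\circ g_{i_n}$ and $\pi(\iii)=g_\iii(o)$, the empty word being sent to $o$. For $\iii\in I^\infty$ put $\pi(\iii)=\lim_n\pi(\iii|_n)$. In both cases we write
\begin{equation*}
  A_k=A_k(\iii)=Dg_{i_k}\bigl(\pi(\sigma^k\iii)\bigr).
\end{equation*}
The sub-attractors are exactly the sets $E_K=\pi(K)$ with $K$ a subshift. Given a sub-attractor $E$, take $K=\{\iii:\pi(\sigma^n\iii)\in E\text{ for all }n\ge0\}$, as in \cite[\S2]{KV}.

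Let $\alpha_1(A)\ge\cdots\ge\alpha_d(A)$ be the singular values of a matrix $A$. For $0\le t\le d$ set $t_l=\min\{1,\max\{0,t-l+1\}\}$ and $\fii^t(A)=\prod_{l=1}^d\alpha_l(A)^{t_l}$. For $t>d$ set $\fii^t(A)=|\det A|^{t/d}$. The \emph{pressure} of a subshift and the \emph{energy} of an ergodic measure are
\begin{align*}
  P_K(t)&=\lim_{n\to\infty}\tfrac1n\log\sum_{\jjj\in K_n}\sup_{\iii\in K\cap[\jjj]}\fii^t\bigl(A_1(\iii)\cdots A_n(\iii)\bigr),\\
  \Lambda^t(\mu)&=\lim_{n\to\infty}\tfrac1n\int\log\fii^t\bigl(A_1(\iii)\cdots A_n(\iii)\bigr)\,d\mu(\iii).
\end{align*}
The function $P_K$ has a unique zero. So does $t\mapsto h(\mu)+\Lambda^t(\mu)$, and its zero is the \emph{Lyapunov dimension} $\diml(\mu)$. The Lyapunov exponents $0<\chi_1^\mu\le\cdots\le\chi_d^\mu$ are the almost sure limits of $-\frac1n\log\alpha_l(A_1\cdots A_n)$. For a vector $\chi=(\chi_1,\ldots,\chi_d)$ and $0\le t\le d$ we write $\chi(t)=\sum_lt_l\chi_l$, so that $\Lambda^t(\mu)=-\chi^\mu(t)$.

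We use the following known facts. The first two are the main results of Feng and Simon \cite{FS1}. The third follows from the subadditive variational principle of Cao, Feng, and Huang \cite{CFH}, because $h+\Lambda^s$ is affine and upper semicontinuous on invariant measures.

\begin{theorem}\label{thm:known}
Consider a smooth IFS, an ergodic measure $\mu$, and a subshift $K$ with $P_K(s)=0$. Then
\begin{enumerate}
\item the upper local dimension of $\mu\circ\pi^{-1}$ is at most $\diml(\mu)$ almost everywhere,
\item $\dimm(E_K)\le s$,
\item some ergodic measure supported on $K$ has Lyapunov dimension $s$.
\end{enumerate}
\end{theorem}

We now describe the perturbations. Fix maps $f_i\colon Z\to\R^d$ with $\theta$-H\"older derivatives, and a set $J\subset I$. Our standing assumption is
\begin{equation}\label{eq:standing}
  f_i\text{ is affine with }\|Df_i\|\le\eta<\tfrac12\text{ for all }i\notin J,
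  \qquad\text{and }\theta=1\text{ if }J\ne I.
\end{equation}
Choose a $C^\infty$ function $\psi\colon\R^d\to[0,1]$ which equals one on the closed ball $B(0,2)$ and vanishes outside $B(0,3)$. For $m\in\N$ let $Y_m$ be a maximal $2^{-m}$-separated subset of $Z$, and for $y\in Y_m$ let
\begin{equation*}
  \psi_{m,y}(x)=2^{-m^2}\psi\bigl(2^m(x-y)\bigr).
\end{equation*}
For $i\notin J$ let $a_i$ be a constant vector. For $i\in J$ let
\begin{equation}\label{eq:field}
  a_i(x)=\sum_{m=1}^\infty\sum_{y\in Y_m}\psi_{m,y}(x)\,T_{i,m,y}(x),
\end{equation}
where each $T_{i,m,y}\colon\R^d\to\R^d$ is affine. The coordinates of the constant vectors and the coefficients of the affine maps are independent and uniformly distributed on $[-1,1]$. Let $\Theta$ be the compact product space of all these numbers and $\PP$ the product measure. We also write $a$ for a point of $\Theta$. For every $k$, the series \eqref{eq:field} converges in $C^k(Z)$ uniformly on $\Theta$. Thus $a_i$ is $C^\infty$ and depends continuously on the coefficients.

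Let $\Theta_0$ be the open set of $a\in\Theta$ for which $g=f+a$ is a smooth IFS, and let $\pi_a$ be its projection. If $g_i$ is replaced by $g_i+\phi t$, where $\phi$ is a smooth real function and $t\in\R^d$, then the derivative of $\pi_a(\iii)$ with respect to $t$ is
\begin{equation}\label{eq:derivative}
  \sum_{k\,:\,i_k=i}\phi\bigl(\pi_a(\sigma^k\iii)\bigr)A_1\cdots A_{k-1}.
\end{equation}
For finite words this is the chain rule. For infinite words it follows by uniform convergence, which also shows that \eqref{eq:derivative} is continuous on $\Theta_0\times I^\infty$.

\section{Ergodic measures}

We first reduce lower bounds for all ergodic measures to an estimate on pairs of words. The following lemma is a standard fact from universal coding.

\begin{lemma}\label{lem:universal}
There is a probability measure $Q$ on $I^\infty$ such that, for every ergodic $\mu$, we have $-\frac1n\log Q([\iii|_n])\to h(\mu)$ for $\mu$-almost all $\iii$.
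\end{lemma}

\begin{proof}
Let $Q=\sum_{p\ge1}2^{-p}Q_p$, where $Q_p$ runs through the Markov measures of all finite orders with uniform initial distribution and positive rational transition probabilities. By Birkhoff's theorem, $-\frac1n\log Q_p([\iii|_n])$ converges $\mu$-almost surely to a constant, and the infimum of these constants is $h(\mu)$. This bounds the upper limit. The set where $Q([\iii|_n])>n^2\mu([\iii|_n])$ has $\mu$-measure at most $n^{-2}$. Hence the Borel--Cantelli lemma and the Shannon--McMillan--Breiman theorem bound the lower limit.
\end{proof}

Let $U\subset\Theta_0$ be a Borel set on which \eqref{eq:bilip} holds with fixed constants. A \emph{class} of words of length $N$ is a Borel map $a\mapsto W(a)\subset I^N$ defined on $U$.

\begin{proposition}\label{prop:criterion}
Let $s,c,b,\eps>0$ satisfy $bs\le c$ and $\ualpha<e^{-b}$, and put $r_N=e^{-bN}$. Suppose that for every large $N$ we are given at most $e^{\eps N}$ classes, each satisfying
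\begin{equation}\label{eq:criterion}
  \PP\{a\in U:\iii,\jjj\in W(a)\text{ and }|\pi_a(\iii)-\pi_a(\jjj)|\le r_N\}\le e^{c|\iii\wedge\jjj|+\eps N}r_N^s
\end{equation}
for all distinct $\iii,\jjj\in I^N$. Then almost every $a\in U$ has the following property. If $\mu$ is ergodic, $h(\mu)>c$, and for $\mu$-almost all $\iii$ the word $\iii|_N$ lies in one of the sets $W(a)$ for all large $N$, then
\begin{equation*}
  \dimh(\mu\circ\pi_a^{-1})\ge s-8\eps/b.
\end{equation*}
\end{proposition}

\begin{proof}
Since $bs\le c$, the inequality \eqref{eq:criterion} also holds for $\iii=\jjj$. Let $F_N$ be the set of $\iii\in I^N$ with $Q([\iii|_n])\le e^{-cn+\eps N}$ for all $0\le n\le N$. Let $S_N(a)$ be the sum of $Q([\iii])Q([\jjj])$ over all classes $W$ and all $\iii,\jjj\in F_N\cap W(a)$ with $|\pi_a(\iii)-\pi_a(\jjj)|\le r_N$. For fixed $\iii$, the words $\jjj$ with $|\iii\wedge\jjj|=n$ have total mass at most $Q([\iii|_n])$. Therefore
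\begin{equation*}
  \int_US_N\,d\PP\le(N+1)e^{3\eps N}r_N^s.
\end{equation*}
By the Borel--Cantelli lemma, almost every $a\in U$ satisfies $S_N(a)\le e^{4\eps N}r_N^s$ for all large $N$. Fix such an $a$, and only then a measure $\mu$ as in the statement.

Let $G_N$ consist of the words $\iii\in F_N$ which lie in some $W(a)$ and satisfy $\mu([\iii])\le e^{\eps N}Q([\iii])$. By Lemma \ref{lem:universal} and the Shannon--McMillan--Breiman theorem, $\mu$-almost every $\iii$ has $\iii|_N\in G_N$ for all large $N$. Put $\nu_N=\sum_{\iii\in G_N}\mu([\iii])\delta_{\pi_a(\iii)}$, and partition $\R^d$ into grid cubes $D$ of diameter $r_N$. The Cauchy--Schwarz inequality, applied to the sum over the classes, gives
\begin{equation*}
  \sum_D\nu_N(D)^2\le e^{\eps N}e^{2\eps N}S_N(a)\le e^{7\eps N}r_N^s.
\end{equation*}
Call $D$ light if $\nu_N(D)\le e^{8\eps N}r_N^s$. The remaining cubes have total $\nu_N$-measure at most $e^{-\eps N}$.

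Let $\Omega_M$ be the set of $\iii\in I^\infty$ such that, for all $N\ge M$, the word $\iii|_N$ belongs to $G_N$ and $\pi_a(\iii|_N)$ lies in a light cube. Then $\mu(\Omega_M)\to1$. For large $N$ we have $|\pi_a(\iii)-\pi_a(\iii|_N)|\le r_N$, and so
\begin{equation*}
  \mu\bigl(\Omega_M\cap\pi_a^{-1}(B(x,r_N))\bigr)\le C_d\,r_N^{s-8\eps/b}
\end{equation*}
for all $x\in\R^d$. The mass distribution principle completes the proof.
\end{proof}

For the rest of this section we fix one smooth IFS. Put
\begin{equation*}
  m_N=\lceil N^{1/3}\rceil\quad\text{and}\quad\rho_N=10\cdot2^{-m_N}.
\end{equation*}
A time $k\in\{0,\ldots,N\}$ is \emph{isolated} for $\iii\in I^N$ if $|\pi(\sigma^k\iii)-\pi(\sigma^q\iii)|\ge\rho_N$ for every $q\in\{0,\ldots,N\}\setminus\{k\}$.

\begin{lemma}\label{lem:isolated}
If $\mu$ is ergodic and $\dimh(\mu\circ\pi^{-1})>0$, then for $\mu$-almost all $\iii$, all but $o(N)$ times are isolated for $\iii|_N$.
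\end{lemma}

\begin{proof}
Extend $\mu$ to two-sided sequences, and put $z_k=\pi(i_{k+1},i_{k+2},\ldots)$ for $k\in\mathbb Z$. Let $\mu^-$ be the conditional measure given the past $(i_k)_{k\le0}$. The quantity $-\log\mu^-([\iii|_n])$ is a Birkhoff sum of a function with integral $h(\mu)$. By this, the Shannon--McMillan--Breiman theorem, and the hypothesis, there is $\tau>0$ such that almost surely
\begin{equation*}
  \mu^-([\iii|_n])\le e^{\tau n}\mu([\iii|_n])\quad\text{and}\quad
  \mu\circ\pi^{-1}\bigl(B(z_0,(2+\diam Z)\ualpha^n)\bigr)\le e^{-2\tau n}
\end{equation*}
for all large $n$. Let $\Omega_M$ be the set where both hold for all $n\ge M$.

For $q\ge1$ let $y_q$ be the fixed point of $g_{i_{-q+1}}\circ\cdots\circ g_{i_0}$. It depends only on the past, and $|z_0-z_{-q}|\ge(1-\ualpha)|z_0-y_q|$. Fix the past and $n\ge M$. The cylinders of level $n$ which meet $\Omega_M\cap\{|z_0-y_q|\le\ualpha^n\}$ all project into one of the balls considered above. Their total $\mu^-$-measure is thus at most $e^{-\tau n}$. Integrating over the past, we obtain
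\begin{equation*}
  \mu\bigl(\Omega_M\cap\{|z_0-y_q|\le\ualpha^n\}\bigr)\le e^{-\tau n}.
\end{equation*}
Letting $n\to\infty$ shows that $z_0\ne y_q$ almost surely. Taking $n=\lceil q^{1/4}\rceil$ and using the Borel--Cantelli lemma, we conclude that almost surely
\begin{equation*}
  \zeta(\iii)=\inf_{q\ge1}\ualpha^{\,-q^{1/4}}|z_0-z_{-q}|>0.
\end{equation*}

Suppose that $0\le q<k\le N$ and $|z_k-z_q|\le4\rho_N$. Then $\zeta(\sigma^k\iii)\le4\rho_N\ualpha^{\,-N^{1/4}}$, and this bound tends to zero. By Birkhoff's theorem there are only $o(N)$ such $k$. Let $R$ consist of these times and the times $N-\sqrt N<k\le N$, and put $x_k=\pi(\sigma^k(\iii|_N))$. For large $N$ and $k\notin R$ we have $|x_k-z_k|\le\rho_N$, so these points $x_k$ are more than $2\rho_N$ apart. Consequently each $x_q$ with $q\in R$ is within $\rho_N$ of at most one of them. At most $2\#R=o(N)$ times fail to be isolated.
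\end{proof}

We need the multiplicative ergodic theorem in a form which tolerates small errors. Let $\eps>0$ and $0<\chi_1\le\cdots\le\chi_d$. Given $\iii\in I^N$, $n\le N$, and a sequence $v=(v_0,\ldots,v_n)$ in $\R^d$, define
\begin{equation*}
  (\partial v)_k=v_{k-1}-A_k(\iii)v_k\quad(1\le k\le n),\qquad
  \|v\|_l=\max_ke^{\chi_l(n-k)}|v_k|.
\end{equation*}
The same weights define $\|\partial v\|_l$. We say that $\iii$ is \emph{$(\chi,\eps)$-regular} if for every $0\le n\le N/2$ there is an orthonormal basis of $\R^d$ such that
\begin{equation}\label{eq:regular}
  \|v\|_l\le e^{\eps N}\bigl(|\Pi_lv_n|+e^{\chi_ln}|v_0|+\|\partial v\|_l\bigr)
\end{equation}
for all $v$ and all $1\le l\le d$. Here $\Pi_l$ is the orthogonal projection onto the span of the last $d-l$ basis vectors. Regularity is a closed condition on the matrices $A_k(\iii)$. The next lemma is an estimate of Lyapunov--Perron type.

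\begin{lemma}\label{lem:regular}
Suppose that $\mu$ is ergodic, $e^\eps<\ualpha^{\,-\theta/2}$, and $|\chi_l-\chi_l^\mu|<\eps/4$ for all $l$. Then for $\mu$-almost all $\iii$, the word $\iii|_N$ is $(\chi,\eps)$-regular for all large $N$.
\end{lemma}

\begin{proof}
We work first with the matrices $A_k$ of the infinite word. Oseledets' theorem, applied to their inverses, provides a basis $e_1,\ldots,e_d$ for which the vectors $e_p(k)=(A_1\cdots A_k)^{-1}e_p$ have length $\exp(k\chi_p^\mu+o(k))$. The absolute value of their determinant is $\exp(k\sum_p\chi_p^\mu+o(k))$. By Cramer's rule the dual basis satisfies $|e_p^*(k)|\le\exp(-k\chi_p^\mu+o(k))$. Thus, with $M=e^{\eps N/4}$,
\begin{equation*}
  |e_p(k)|\le Me^{\chi_pk}\quad\text{and}\quad|e_p^*(k)|\le Me^{-\chi_pk}
\end{equation*}
for all $k\le N/2$, provided $N$ is large.

Fix $n\le N/2$, and obtain the orthonormal basis from $e_1(n),\ldots,e_d(n)$ by the Gram--Schmidt process. Write $v_k=\sum_p\xi_p(k)e_p(k)$. Since $A_qe_p(q)=e_p(q-1)$, we have
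\begin{equation*}
  |\xi_p(q-1)-\xi_p(q)|=|e_p^*(q-1)\cdot(\partial v)_q|\le CMe^{-\chi_pq-\chi_l(n-q)}\|\partial v\|_l.
\end{equation*}
If $p>l$, then $|\xi_p(n)|\le Me^{-\chi_pn}|\Pi_lv_n|$, and we sum the increments over $k<q\le n$. If $p\le l$, then $|\xi_p(0)|\le M|v_0|$, and we sum over $1\le q\le k$. In both sums $(\chi_p-\chi_l)(k-q)\le0$. Hence
\begin{equation*}
  e^{\chi_l(n-k)}|\xi_p(k)e_p(k)|\le CNM^2\bigl(|\Pi_lv_n|+e^{\chi_ln}|v_0|+\|\partial v\|_l\bigr).
\end{equation*}
This gives \eqref{eq:regular} for the matrices $A_k(\iii)$, with the smaller constant $CNe^{\eps N/2}$. Replacing them by $A_k(\iii|_N)$ changes $\|\partial v\|_l$ by at most $C\ualpha^{\theta N/2}\|v\|_l$. For large $N$ this error can be absorbed in the left-hand side.
\end{proof}

\begin{lemma}\label{lem:volume}
Let $\iii\in I^N$ be $(\chi,\eps)$-regular, $L=e^{\eps N}$, $n\le N/2$, $r>0$, and $0<s\le d$. Let $\VV$ be a set of sequences $(v_0,\ldots,v_n)$ with $|v_0|\le r$ and $|v_n|\le\diam Z$. Suppose that every difference $w$ of two members of $\VV$ satisfies
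\begin{equation}\label{eq:error}
  \|\partial w\|_l\le(2L)^{-1}\|w\|_l+re^{\chi_ln}\qquad(1\le l\le d).
\end{equation}
Then the closure $S$ of $\{v_n:v\in\VV\}$ has Lebesgue measure at most $CL^de^{\chi(s)n}r^s$, where $C$ depends only on $Z$.
\end{lemma}

\begin{proof}
By \eqref{eq:regular} and \eqref{eq:error}, all $x,y\in S$ satisfy
\begin{equation*}
  |x-y|\le6L\bigl(|\Pi_l(x-y)|+re^{\chi_ln}\bigr).
\end{equation*}
Use the coordinates given by the orthonormal basis, and let $S_l$ be the projection of $S$ onto the coordinates $l,\ldots,d$. When the coordinates $l+1,\ldots,d$ are fixed, the section of $S_l$ has diameter at most
\begin{equation*}
  \min\{2\diam Z,6Lre^{\chi_ln}\}\le CL(re^{\chi_ln})^{s_l}.
\end{equation*}
Apply Fubini's theorem for $l=1,\ldots,d$, and recall that $\sum_ls_l=s$.
\end{proof}

\section{Transversality}

In this section we verify \eqref{eq:criterion}, first crudely and then sharply. The first lemma is the argument of \cite{Fal88,Sol}, which is not disturbed by the letters of $J$.

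\begin{lemma}\label{lem:translation}
Let $\iii$ and $\jjj$ be finite or infinite words whose first letters are distinct and do not belong to $J$. Put $\Delta(a)=\pi_a(\iii)-\pi_a(\jjj)$. There is $p\in\{i_1,j_1\}$ such that
\begin{equation*}
  |\Delta(a)-\Delta(\tilde a)|\ge\frac{1-2\eta}{1-\eta}\,|a_p-\tilde a_p|
\end{equation*}
whenever $a,\tilde a\in\Theta_0$ differ only in the vector $a_p$.
\end{lemma}

\begin{proof}
The segment from $a$ to $\tilde a$ lies in $\Theta_0$. By \eqref{eq:derivative}, the derivative of $\Delta$ with respect to $a_p$ is $\pm\Id$ plus one term for each later occurrence of $p$ in either word. Such a term has norm at most $\eta^q$, where $q\ge1$ counts the preceding letters outside $J$ in that word. Summed over both words and both choices of $p$, these bounds total at most $2\eta/(1-\eta)$. For one choice of $p$, which depends only on the words, they total at most $\eta/(1-\eta)$. Integrate along the segment.
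\end{proof}

\begin{lemma}\label{lem:periodic}
For almost every $a\in\Theta_0$, the map $\pi_a$ is injective on the periodic elements of $I^\infty$.
\end{lemma}

\begin{proof}
Suppose that two different periodic words have the same image. After removing their common prefix, we find a point $x$ and finite words $\iii,\jjj$ with $i_1\ne j_1$ and $g_\iii(x)=x=g_\jjj(x)$. Take these words as short as possible. If $i_1,j_1\notin J$, then Lemma \ref{lem:translation} for $\iii\iii\cdots$ and $\jjj\jjj\cdots$ shows that $a$ lies in a null set determined by $\iii$ and $\jjj$.

Otherwise we may assume that $i_1\in J$. By minimality, neither of the two cycles passes through $x$ at an intermediate time. Hence the map $g_{i_1}$ is applied to the point $x_1=g_{\sigma\iii}(x)$ once in the first cycle and never in the second. Choose $\psi_{m,y}$ which is nonzero at $x_1$ and vanishes at the other points of the two cycles. A change in the constant term of $T_{i_1,m,y}$ then keeps $x$ as the fixed point of $g_\jjj$ and moves $g_\iii(x)$. So for given $\iii,\jjj,m,y$ and given values of all the other coefficients, at most one value of this constant term produces the situation described. The claim follows from Fubini's theorem and a countable union.
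\end{proof}

\begin{lemma}\label{lem:crude}
Almost every point of $\Theta_0$ has a neighborhood $U$ and a constant $C$ such that
\begin{equation}\label{eq:crude}
  \PP\{a\in U:|\pi_a(\iii)-\pi_a(\jjj)|\le r\}\le Cr
\end{equation}
for all $r>0$ and all $\iii,\jjj\in I^\infty$ with $i_1\ne j_1$.
\end{lemma}

\begin{proof}
Fix a parameter satisfying the conclusion of Lemma \ref{lem:periodic}, and write $g$ and $\pi$ for its IFS and projection. By compactness it is enough to prove \eqref{eq:crude} for the pairs close to a given pair $(\iii,\jjj)$. This is trivial if $\pi(\iii)\ne\pi(\jjj)$, and it follows from Lemma \ref{lem:translation} if $i_1,j_1\notin J$. Assume therefore that $\pi(\iii)=\pi(\jjj)=x$ and $i_1\in J$.

Let $y\in Y_m$ be within $2^{-m}$ of $\pi(\sigma\iii)$, and let $t$ be the constant term of $T_{i_1,m,y}$. For $\hhh\in\{\iii,\jjj\}$ let
\begin{equation*}
  M(\hhh)=\sum Dg_{\hhh|_k}(x),
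\end{equation*}
summed over all $k\ge0$ with $\pi(\sigma^k\hhh)=x$ and $h_{k+1}=i_1$. By \eqref{eq:derivative}, the injectivity of $g_{i_1}$, and dominated convergence,
\begin{equation*}
  2^{m^2}D_t\bigl(\pi(\iii)-\pi(\jjj)\bigr)\to M(\iii)-M(\jjj)\quad\text{as }m\to\infty.
\end{equation*}
We claim that the limit is invertible.

Suppose that no finite word beginning with $i_1$ fixes $x$. Then each sum has at most one term. Thus $M(\iii)=\Id$ and $\|M(\jjj)\|<1$.

In the opposite case, the conclusion of Lemma \ref{lem:periodic} shows that the words fixing $x$ are the powers of a single word, which begins with $i_1$. Let $B$ be the derivative at $x$ of the corresponding map. Then $M(\jjj)=0$ and $M(\iii)=\sum_{0\le k<q}B^k$ for some $1\le q\le\infty$. Since $\|B\|<1$, this matrix is invertible, and the claim follows.

Now fix $m$ so large that the derivative is invertible. By continuity, the derivative stays as close as we wish to this invertible matrix for all nearby pairs and all parameters in a small product neighborhood. The difference of the two projections is there a uniformly bi-Lipschitz function of $t$. Fubini's theorem bounds the probability by $\min\{1,Cr^d\}$, which implies \eqref{eq:crude}.
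\end{proof}

\begin{proposition}\label{prop:positive}
For almost every $a\in\Theta_0$, every ergodic measure $\mu$ with $h(\mu)>0$ satisfies $\dimh(\mu\circ\pi_a^{-1})>0$.
\end{proposition}

\begin{proof}
Countably many neighborhoods $U$ from Lemma \ref{lem:crude} cover almost all of $\Theta_0$. We may assume that \eqref{eq:bilip} holds with fixed constants on each of them. Let $0<s\le1$ and $c=s\log(1/\lalpha)$, and choose $b$ as in Proposition \ref{prop:criterion}.

Let $\iii,\jjj\in I^N$ be distinct and $n=|\iii\wedge\jjj|$. Extend them arbitrarily to infinite words $\iii',\jjj'$. If $N$ is large and $|\pi_a(\iii)-\pi_a(\jjj)|\le r_N$, then
\begin{equation*}
  |\pi_a(\sigma^n\iii')-\pi_a(\sigma^n\jjj')|\le3\lalpha^{-n}r_N.
\end{equation*}
In $U$ this has probability at most $\min\{1,C\lalpha^{-n}r_N\}\le C^se^{cn}r_N^s$. Hence \eqref{eq:criterion} holds for the single class $W(a)=I^N$ and any $\eps>0$. Take $\eps<bs/8$, and apply Proposition \ref{prop:criterion} along a sequence $s\to0$.
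\end{proof}

We turn to the sharp estimate. Fix $\lalpha$ and $\ualpha$, and let $U$ be the set of all $a\in\Theta_0$ satisfying \eqref{eq:bilip}. Fix $0<s\le d$, numbers $c,b,\eps>0$, and $0<\chi_1\le\cdots\le\chi_d$ such that
\begin{equation}\label{eq:constants}
  \chi(s)\le c,\qquad bs\le c/2,\qquad\ualpha<e^{-b}<\lalpha^{3\eps}e^{-3\eps/\theta}.
\end{equation}
Let $W_0(a)$ be the set of $(\chi,\eps)$-regular words of length $N$ which contain no letter of $J$. For a set $B\subset\{0,\ldots,N-1\}$ with $\#B\le\gamma N$ and a map $\beta\colon B\to I$, let $W_{B,\beta}(a)$ be the set of $(\chi,\eps)$-regular words $\iii\in I^N$ such that
\begin{enumerate}
\item[(a)] $i_{k+1}=\beta(k)$ for all $k\in B$,
\item[(b)] every $k\in\{0,\ldots,N-1\}\setminus B$ is isolated for $\iii$,
\item[(c)] every interval of length $\eps N$ in $[1,N-1]$ contains an integer $k\notin B$ with $i_k\in J$.
\end{enumerate}
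We choose $\gamma>0$ so small that the total number of these classes is at most $e^{\eps N}$ for large $N$.

\begin{proposition}\label{prop:sharp}
There is $C_0\ge1$, depending only on $d$, $\theta$, and $\lalpha$, such that for large $N$ all the classes $W_0$ and $W_{B,\beta}$ satisfy \eqref{eq:criterion} with $C_0\eps$ in place of $\eps$.
\end{proposition}

\begin{proof}
Fix a class and distinct $\iii,\jjj\in I^N$, and put $n=|\iii\wedge\jjj|$. If $n>N/2$, the asserted bound is at least one, so assume that $n\le N/2$. Write
\begin{equation*}
  r=r_N,\qquad m=m_N,\qquad L=e^{\eps N},\qquad\delta=L^{-3/\theta},
\end{equation*}
and
\begin{equation*}
  x_k=\pi_a(\sigma^k\iii),\qquad x_k'=\pi_a(\sigma^k\jjj),\qquad\Delta_k=x_k-x_k'.
\end{equation*}
The constants $C$ below do not depend on $N$, the class, or the words. We split the event in \eqref{eq:criterion} into three parts:
\begin{enumerate}
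\item[(I)] the class is $W_{B,\beta}$ and $|\Delta_n|\ge\delta$,
\item[(II)] the class is $W_{B,\beta}$, $|\Delta_n|<\delta$, and $i_{n+1}$ or $j_{n+1}$ belongs to $J$,
\item[(III)] $i_{n+1},j_{n+1}\notin J$, and either $|\Delta_n|<\delta$ or the class is $W_0$.
\end{enumerate}
Say that $T_{i,m,y}$ \emph{acts at step $q$} of $\iii$ if $i_q=i$ and $\psi_{m,y}(x_q)\ne0$, and likewise for $\jjj$.

\smallskip
\emph{Choice of a coefficient in} (I). We have $r\ge|\Delta_0|\ge\lalpha^n\delta$, so \eqref{eq:constants} gives $n\ge3\eps N$. By (c) there is $k\in[n-2\eps N,n-\eps N]$ with $k\notin B$ and $i_k=j_k\in J$. For large $N$,
\begin{equation}\label{eq:distance}
  \lalpha^{2\eps N}\delta\le|\Delta_k|\le\ualpha^{\eps N}\diam Z\le2^{-m}.
\end{equation}
Choose $y\in Y_m$ within $2^{-m}$ of $x_k$, and let $T=T_{i_k,m,y}$. Then $\psi_{m,y}(x_k)=\psi_{m,y}(x_k')=2^{-m^2}$. Since $k$ is isolated for both words, $T$ acts at no other step of either word.

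\smallskip
\emph{Choice of a coefficient in} (II). By symmetry assume that $i_{n+1}\in J$. Since $i_{n+1}\ne j_{n+1}$, condition (a) shows that $n\notin B$. Thus $n$ is isolated for both words. Put $k=n+1$, choose $y\in Y_m$ within $2^{-m}$ of $x_k$, and let $T=T_{i_k,m,y}$. Again $\psi_{m,y}(x_k)=2^{-m^2}$. If $T$ acts at step $q$ of $\iii$, then $|x_{q-1}-x_n|\le4\cdot2^{-m}$, and so $q=k$. If it acts at step $q$ of $\jjj$, then $|x_{q-1}'-x_n'|\le4\cdot2^{-m}+\delta<\rho_N$. This would give $q=k$, which is impossible because $j_k\ne i_k$. Thus $T$ acts only at step $k$ of $\iii$.

\smallskip
\emph{The probability of} (I) \emph{and} (II). There are $e^{o(N)}$ pairs $(k,y)$. Fix one, and consider the part of the event for which the properties just listed hold with this pair. Fix all coefficients except those of $T$, and call a value of $T$ admissible if it gives a parameter in this part of the event.

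Descending from $x_N=x_N'=o$, we see that the points $x_k$ and $x_k'$ are the same for all admissible values. Moreover, $T$ does not act at the steps $1,\ldots,k-1$. So the portions $x_{k-1},\ldots,x_0$ and $x_{k-1}',\ldots,x_0'$ of all admissible orbits may be computed with the maps belonging to any one admissible value.

Consider the admissible values for which $x_{k-1}'$ is a prescribed point and $x_{k-1}$ lies in a prescribed cube of diameter $\delta$. Use one of them to define the matrices $A_q$ and the operator $\partial$. Let $\VV$ be the set of the sequences $(\Delta_0,\ldots,\Delta_{k-1})$ given by these values. The points $x_q'$, $q<k$, are common to all of them. A difference $w$ of two members of $\VV$ is therefore the difference of two orbits of the same maps, both within $\delta$ of the reference orbit. Hence
\begin{equation*}
  |(\partial w)_q|\le C\delta^\theta|w_q|=CL^{-3}|w_q|,
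\end{equation*}
and \eqref{eq:error} holds for large $N$. Apply Lemma \ref{lem:volume} with $k-1\le n$ in place of $n$, and sum over the cubes. We find that for each value of $x_{k-1}'$, the possible values of $x_{k-1}$ lie in a set of Lebesgue measure at most
\begin{equation}\label{eq:V}
  V=C\delta^{-d}L^de^{cn}r^s.
\end{equation}

Now keep $x_k$ and $x_k'$ at their common admissible positions and let $T$ be random. In case (II) the point $x_{k-1}'$ does not vary, and $g_{i_k}(x_k)$ is a fixed vector plus $2^{-m^2}T(x_k)$. Its density is at most $2^{dm^2}$, so the admissible values have probability at most $2^{dm^2}V$.

In case (I), the pair $(g_{i_k}(x_k),g_{i_k}(x_k'))$ is a fixed vector plus $2^{-m^2}(T(x_k),T(x_k'))$. The difference $T(x_k)-T(x_k')$ depends only on the linear part of $T$, and has density at most $C|\Delta_k|^{-d}$. Given the linear part, $T(x_k')$ has density at most one. Since $x_{k-1}'\in Z$, it follows from \eqref{eq:distance} that the admissible values have probability at most
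\begin{equation*}
  C2^{2dm^2}(\lalpha^{2\eps N}\delta)^{-d}V.
\end{equation*}

\smallskip
\emph{The probability of} (III). Here $J\ne I$, so $\theta=1$ and $\delta=L^{-3}$. Apply Lemma \ref{lem:translation} to $\sigma^n\iii$ and $\sigma^n\jjj$, and fix all coefficients except the vector $t=a_p$ which it provides. Consider the values of $t$ which belong to the event and to a prescribed cube of diameter $\delta$. Use one of them to define $A_q$ and $\partial$. Let $t,\tilde t$ be two of these values, write $\Delta=(\Delta_0,\ldots,\Delta_n)$, and put $w=\Delta(t)-\Delta(\tilde t)$. By Lemma \ref{lem:translation},
\begin{equation}\label{eq:tw}
  |t-\tilde t|\le C|w_n|\le C\|w\|_l.
\end{equation}

If the class is $W_0$, all the maps involved are affine and $\partial w=0$. Otherwise $|\Delta_q|<\delta$ for $q\le n$. For $1\le q\le n$ we have $\Delta_{q-1}=\hat A_q\Delta_q$, where
\begin{equation*}
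  \hat A_q=\int_0^1Dg_{i_q}(x_q'+u\Delta_q)\,du.
\end{equation*}
All orbit points are Lipschitz functions of $t$ with constant $(1-\ualpha)^{-1}$, and the functions $Dg_i$ do not depend on $t$. Therefore
\begin{equation*}
  \|\hat A_q(t)-A_q\|\le C\delta\quad\text{and}\quad\|\hat A_q(t)-\hat A_q(\tilde t)\|\le C|t-\tilde t|.
\end{equation*}
The first bound, used at $\tilde t$, and \eqref{eq:regular} give $\|\Delta(\tilde t)\|_l\le2L(\delta+re^{\chi_ln})$. Furthermore,
\begin{equation*}
  (\partial w)_q=(\hat A_q(t)-A_q)w_q+(\hat A_q(t)-\hat A_q(\tilde t))\Delta_q(\tilde t).
\end{equation*}
Using \eqref{eq:tw} and $|t-\tilde t|\le\delta$, we obtain
\begin{equation*}
  \|\partial w\|_l\le C\delta\|w\|_l+CL|t-\tilde t|(\delta+re^{\chi_ln})\le CL\delta\bigl(\|w\|_l+re^{\chi_ln}\bigr).
\end{equation*}
As $L\delta=L^{-2}$, the inequality \eqref{eq:error} holds for large $N$. By \eqref{eq:tw}, $t$ is a Lipschitz function of $\Delta_n$. Lemma \ref{lem:volume} and summation over the cubes now bound the probability of (III) by $CV$, with $V$ as in \eqref{eq:V}.

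\smallskip
Finally, $m^2=o(N)$. The three probabilities add up to at most
\begin{equation*}
  e^{o(N)}\lalpha^{-2d\eps N}\delta^{-2d}L^de^{cn}r^s,
\end{equation*}
and we may take $C_0=1+d+6d/\theta+2d\log(1/\lalpha)$.
\end{proof}

\section{Dimension results}

We can now prove the main theorem. The pressure and the Lyapunov dimension in it are those of the perturbed system $f+a$.

\begin{theorem}\label{thm:main}
Let $f_i\colon Z\to\R^d$, $i\in I$, have H\"older derivatives, and let $J\subset I$. If $J\ne I$, suppose that the derivatives are Lipschitz and that $f_i$ is affine with $\|Df_i\|<\frac12$ for all $i\notin J$. As in Section \ref{sec:setting}, let $a_i$ be a random translation vector for $i\notin J$ and the random $C^\infty$ field \eqref{eq:field} for $i\in J$. Then the following holds for $\PP$-almost every $a$ such that $f+a$ is a smooth IFS.
\begin{enumerate}
\item For every ergodic measure $\mu$, the local dimension of $\mu\circ\pi_a^{-1}$ exists and equals $\min\{\diml(\mu),d\}$ almost everywhere.
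\item Every subshift $K$ supports an ergodic measure $\mu$ with
\begin{equation*}
  \dimh(E_K)=\dimm(E_K)=\dimh(\mu\circ\pi_a^{-1})=\min\{s,d\},
\end{equation*}
where $E_K=\pi_a(K)$ and $P_K(s)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For every rational choice of $\lalpha,\ualpha,s,c,b,\eps,\chi$ satisfying \eqref{eq:constants}, apply Proposition \ref{prop:criterion} to the classes of Proposition \ref{prop:sharp}. Remove from $\Theta_0$ the resulting countably many null sets, together with the null set of Proposition \ref{prop:positive}. Fix a remaining parameter $a$, and rational $\lalpha,\ualpha$ for which \eqref{eq:bilip} holds.

Let $\mu$ be ergodic. By Theorem \ref{thm:known}(1), only the lower bound in (1) needs proof, and we may assume that $h(\mu)>0$. Choose rational numbers
\begin{equation*}
  0<s<\min\{\diml(\mu),d\}\quad\text{and}\quad\chi^\mu(s)<c<h(\mu),
\end{equation*}
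and a rational $b>0$ with $bs\le c/2$ and $\ualpha<e^{-b}$. For every sufficiently small rational $\eps>0$ there is a rational vector $\chi$ which satisfies \eqref{eq:constants} and the hypotheses of Lemma \ref{lem:regular}.

We check that for $\mu$-almost all $\iii$, the word $\iii|_N$ belongs to one of the classes for all large $N$. It is regular by Lemma \ref{lem:regular}. If $\mu\{\iii:i_1\in J\}=0$, then it belongs to $W_0(a)$. Suppose that this measure is $\omega>0$. Let $B$ be the set of times in $\{0,\ldots,N-1\}$ which are not isolated, and let $\beta(k)=i_{k+1}$. By Proposition \ref{prop:positive} and Lemma \ref{lem:isolated}, $\#B=o(N)$. By Birkhoff's theorem, every interval of length $\eps N$ in $[1,N-1]$ contains $\omega\eps N+o(N)$ integers $k$ with $i_k\in J$, uniformly in the interval. Hence $\iii|_N\in W_{B,\beta}(a)$ for large $N$.

It follows that
\begin{equation*}
  \dimh(\mu\circ\pi_a^{-1})\ge s-8C_0\eps/b.
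\end{equation*}
Letting $\eps\to0$ and then $s\to\min\{\diml(\mu),d\}$ proves (1).

For (2), let $P_K(s)=0$ and take the measure given by Theorem \ref{thm:known}(3). By (1) and Theorem \ref{thm:known}(2),
\begin{equation*}
  \min\{s,d\}=\dimh(\mu\circ\pi_a^{-1})\le\dimh(E_K)\le\dimm(E_K)\le\min\{s,d\}.\qedhere
\end{equation*}
\end{proof}

\section{Remarks and examples}

We finish by describing the two extreme choices of $J$, and by showing that a map which is only translated cannot in general be relieved of either condition in \eqref{eq:standing}: affinity or the norm bound.

\begin{remark}
(1) Let $J=\emptyset$ and $f_i(x)=A_ix+b_i$, where $A_i$ is invertible, $\|A_i\|<\frac12$, and $b_i\in\mathbb Z^d$. If $Z$ is a large ball, then $\Theta_0=[-1,1]^{d\kappa}$ and $\PP$ is normalized Lebesgue measure. Varying the vectors $b_i$, we recover \cite[Theorem 5.2]{KV}.

(2) Let $J=I$ and $2\le k\le\infty$. The tuple $f$ is now arbitrary. Thus every translate of the set of $C^k$ systems violating the conclusion of Theorem \ref{thm:main} is null for one compactly supported measure, the law of $a$. This is the transverse measure property which underlies prevalence \cite{HSY}. Every $C^k$-neighborhood of $a=0$ has positive probability, so the systems satisfying the conclusion are dense among all $C^k$ smooth IFSs.

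(3) The subshift in Theorem \ref{thm:main} may depend on $a$. For instance, the topological boundary of the attractor is a sub-attractor, because the maps are open. Its Hausdorff and Minkowski dimensions therefore agree almost surely.
\end{remark}

\begin{example}\label{ex:nonlinear}
We construct a planar $C^\infty$ system with $\|Df_i\|<\frac12$ and a subshift $K$ such that $\dimh(E_K)<\dimm(E_K)$ for almost all small translations.

Let $I=\{0,1,2\}$ and $h_i(y)=y/10+(i-1)/2$. The intervals $h_\jjj([-1,1])$, $\jjj\in I^4$, are pairwise disjoint. Assign numbers to eleven words as follows:
\begin{equation*}
\renewcommand{\arraystretch}{1.3}
\begin{array}{cccc|cccc|ccc}
0121&121&21&1&0122&122&22&2&0211&211&11\\ \hline
\frac3{10}&\frac25&\frac14&\frac13&\frac{33}{100}&\frac3{11}&\frac13&\frac13&\frac3{10}&\frac3{10}&\frac13
\end{array}
\end{equation*}
For $i\in I$ and $\jjj\in I^4$, the word $i\jjj$ begins with $\hhh0$ for at most one word $\hhh$ in the table. Choose $C^\infty$ functions $\lambda_i\colon\R\to[\frac14,\frac25]$ so that, whenever there is such an $\hhh$, the function $\lambda_i$ is equal on $h_\jjj([-1,1])$ to the number assigned to $\hhh$. Put
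\begin{equation*}
  f_i(x,y)=\bigl(\lambda_i(y)x,h_i(y)\bigr),\qquad Z=[-\delta,\delta]\times[-1,1].
\end{equation*}
Let $\delta>0$ be small, and let $a_i=(p_i,q_i)$ be vectors of length at most $\delta/2$. Then $f+a$ is a smooth IFS with $\|Df_i\|<\frac12$ on $Z$. The attractor of $(h_i)$ lies in $[-\frac59,\frac59]$. So for small $\delta$, the second coordinate of $\pi_a(\iii)$ lies in $h_{\iii|_4}([-1,1])$ for every $\iii\in I^\infty$.

Let $K'$ be the set of infinite concatenations of the blocks $0121$, $0122$, and $0211$, and let $K=\bigcup_{k=0}^3\sigma^k(K')$. On $F=\pi_a(K')$, each block acts as an affine map with linear part $\operatorname{diag}(10^{-2},10^{-4})$. Multiplying the numbers in the table, we find that the horizontal translations of the three maps are
\begin{align*}
  0121:&\quad p_0+0.30p_1+0.12p_2+0.03p_1,\\
  0122:&\quad p_0+0.33p_1+0.09p_2+0.03p_2,\\
  0211:&\quad p_0+0.30p_2+0.09p_1+0.03p_1.
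\end{align*}
The first two coincide for every $a$. The third is different unless $7p_1=6p_2$. Off this hyperplane, $F$ is a self-affine carpet with two disjoint columns, one containing two disjoint rectangles and the other one. The formulas of Lalley and Gatzouras \cite{LG} apply to it. Since $E_K$ is a finite union of bi-Lipschitz images of $F$, they give
\begin{equation*}
  \dimh(E_K)=\frac{\log(1+\sqrt2)}{\log100}<\frac{\log\sqrt6}{\log100}=\dimm(E_K).
\end{equation*}
This system is triangular, but its autonomous coordinate is the more strongly contracted one. The triangular systems of \cite{FS2} have the opposite order.
\end{example}

\begin{example}\label{ex:norm}
An example of Baker, Fraser, and M\'ath\'e shows that the number $\frac12$ cannot be increased for maps which are only translated. Let $I=\{0,1,2\}$ and $g_i(x)=\lambda x+a_i$ on $\R^2$, where $\frac12<\lambda<1$. Let $K$ consist of the words in which no $1$ occurs anywhere after a $2$. If the vectors $a_i$ are not collinear, an affine change of coordinates moves the three fixed points to $(0,0)$, $(1,0)$, and $(0,1)$. Then $E_K$ is the inhomogeneous self-similar set generated by $g_0$ and $g_1$ with condensation set $\{0\}\times[0,1]$. It is a countable union of segments, so $\dimh(E_K)=1$. By \cite[Theorem 2.2]{BFM}, $\dimm(E_K)=\log(4\lambda)/\log2>1$ for almost every $\lambda\in(\frac12,0.668)$.
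\end{example}

\begin{question}
Our proof uses perturbations at arbitrarily small scales. Does Theorem \ref{thm:main} remain true if the fields \eqref{eq:field} are replaced by polynomials of bounded degree? Does it hold for maps which are only $C^1$?
\end{question}

\end{document}
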